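# Analytic versus topological dimension of PI spaces: two questions of Kleiner and Schioppa

Claude

*Autonomous unpublished manuscript*

**Abstract.** By Bate's theorem, an $n$-dimensional chart of a Lipschitz differentiability space carries $n$ independent families of curves. We study how $n$ relates to the topology of the space and of its blow-ups, and answer two questions of Kleiner and Schioppa. Every $\mathbb R^m$, including the plane, carries a PI structure of analytic dimension one whose blow-ups are all homeomorphic to $\mathbb R^m$. Conversely, for every $n\ge2$ there is an Ahlfors regular PI space of analytic dimension $n$ and Assouad–Nagata dimension one. The second phenomenon has a sharp threshold: in an Ahlfors $Q$-regular space, analytic dimension $n$ can exceed the Assouad–Nagata dimension if and only if $Q\ge n+1$.

## 1. Introduction

A *$p$-PI space* is a complete metric space with a doubling measure $\mu$ such that, for every ball $B$ of radius $r$ and every Lipschitz $f$,
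$$\frac1{\mu(B)}\int_B|f-f_B|\,d\mu\le Cr\Big(\frac1{\mu(CB)}\int_{CB}\operatorname{Lip}(f,x)^p\,d\mu\Big)^{1/p}.$$
Here $f_B$ is the mean and $\operatorname{Lip}(f,x)$ the pointwise Lipschitz constant. Cheeger [C] proved that such spaces are Lipschitz differentiability spaces. We say that the *analytic dimension* is $n$ if all charts of positive measure have dimension $n$.

The *Assouad–Nagata dimension* $\dim_NX$ is the least $m$ with the following property. For some $c$ and every $s>0$, the space $X$ is covered by $m+1$ families, each consisting of sets of diameter at most $cs$ at mutual distance at least $s$. A *weak tangent* is a pointed Gromov–Hausdorff limit of rescalings $(\lambda_jX,x_j)$.

Bate [B] showed that the dimension of a chart is its number of independent Alberti representations. He noted that these families of curves need not combine into rectifiable surfaces, as the Heisenberg group shows. Two basic questions remained. Must they combine into something *topologically* $n$-dimensional? Can one family of curves account for all of differentiation on a manifold? Kleiner and Schioppa [KS, Questions 1.2 and 1.3] posed them as follows.

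1. For $n\ge2$, is there a PI space of analytic dimension $n$ and Assouad–Nagata dimension $1$?
2. Is there a PI space of analytic dimension $1$ which, together with all its weak tangents, is homeomorphic to $\mathbb R^3$, or even to $\mathbb R^2$?

### Previous results

Analytic dimension is bounded by Assouad dimension [S, D1], by Hausdorff dimension [DMR] and by Lipschitz dimension [D2]. Whether $\dim_N$ bounds it is recorded as open in [D2]. In an Ahlfors $n$-regular space of analytic dimension $n$, generic tangents are $n$-dimensional [D1, BL]. The carpets of [MTW] have analytic dimension $2$ and topological dimension $1$, but their generic tangents are planes.

In the other direction, [KS] constructs PI spaces of analytic dimension $1$ and any topological dimension, but these are not manifolds. Carnot groups realise the analytic dimensions $2,\dots,m$ on $\mathbb R^m$. Analytic dimension $1$ on $\mathbb R^m$ is listed as open, even for $m=2,3$, in the 2026 notes [EM]; see also [AE].

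### New results

**Theorem A.** *For every $m\ge2$ there is a metric $d$ on $\mathbb R^m$, inducing the usual topology, such that $(\mathbb R^m,d,\mathcal L^m)$ is a $1$-PI space and the first coordinate is a global chart. Every weak tangent is homeomorphic to $\mathbb R^m$.*

**Theorem B.** *Let $n\ge2$ and $Q>n+1$, or let $(n,Q)=(2,3)$. There is a compact, geodesic, Ahlfors $Q$-regular $1$-PI space $X$ of analytic dimension $n$ with $\dim_NX=1$.*

**Theorem C.** *Let $(X,d,\mu)$ be a complete Lipschitz differentiability space with an $n$-dimensional chart of positive measure. Suppose that for some $s<n+1$ and $c>0$,*
$$\mu(B(x,r))\ge c\,(r/R)^s\mu(B(x,R))\qquad(x\in X,\ 0<r<R).\tag{1.1}$$
*Then at almost every point of the chart, every tangent has topological dimension at least $n$. In particular $\dim_NX\ge n$.*

**Corollary D.** *Let $n\ge2$. An Ahlfors $Q$-regular PI space of analytic dimension $n$ with $\dim_N<n$ exists if and only if $Q\ge n+1$.*

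Theorem A does not assert Ahlfors regularity, nor the quasisymmetric equivalence with $\mathbb R^2$ required in a variant of the second question [DE]. For $n\ge3$ and $Q=n+1$ we obtain only $\dim_N\le n-1$.

### Results used

**(F1)** [B, Theorem 9.5]. Let $(U,\psi)$ be a chart of a Lipschitz differentiability space and $\mathcal C$ any circular cone of positive width. Then $\mu|_U$ has an Alberti representation by fragments $\gamma$ with $(\psi\circ\gamma)'\in\mathcal C\setminus\{0\}$ almost everywhere. A *fragment* is a bi-Lipschitz map from a compact subset of $\mathbb R$.

**(F2)** [K]. A measured Gromov–Hausdorff limit of $1$-PI spaces with uniform constants is a $1$-PI space.

**(F3)** [CKS, the blow-up theorem of §1]. Let $X$ be a doubling Lipschitz differentiability space. At almost every point of an $n$-dimensional chart, every sequence of blow-ups subconverges to a doubling space $(Y,\nu)$ with a map $\varphi:Y\to\mathbb R^n$. For a suitable norm, $\varphi$ is a metric submersion, hence Lipschitz and open. For each unit vector $v$, the measure $\nu$ is an integral of arclength measures on unit-speed geodesics $\gamma:\mathbb R\to Y$ with $(\varphi\circ\gamma)'\equiv v$.

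**(F4)** [LS, LR]. The dimension $\dim_N$ dominates topological dimension, is subadditive under products, and does not increase on passing to tangents.

We also use one elementary fact.

**(F5)** If $\varphi$ is a Lipschitz map to $\mathbb R^n$ with $\operatorname{Lip}(v\cdot\varphi,x)>0$ for all $v\ne0$ and all $x$ in a positive-measure subset of a chart, then the chart has dimension at least $n$. Indeed, the differentials of the components of $\varphi$ are independent.

Constants $c,C$ never depend on scale or location. We write $\operatorname{LIP}$ for the global Lipschitz constant. Section 2 is independent of the rest of the paper.

## 2. Analytically one-dimensional Euclidean spaces

As in [KS], we define a metric by prescribing the diameters of rectangles. We make no identifications. Connectivity comes instead from a few very tall rectangles in each subdivision.

### 2.1 Cells

Let $M\ge25$ be a multiple of $5$, to be fixed in Lemma 2.3. Put $\Lambda=10M$ and $r_k=M^{-k}$. Divide the square $[0,1]^2$, with coordinates $(t,y)$, into $M$ columns and $\Lambda$ rows. Then merge rectangles as follows.

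* In each column over $[\frac15,\frac25]$, merge those with $y\in[0,\frac25]$ into one rectangle, and those with $y\in[\frac35,1]$ into another.
* In each column over $[\frac35,\frac45]$, merge those with $y\in[\frac15,\frac45]$ into one rectangle.

The resulting rectangles are the *children* of the square. The merged ones are *tall* and the others *thin*. Children of any axis-parallel rectangle are defined by affine rescaling.

Choose a thin child in the interior of the unit square, and let $T$ be the affine rescaling taking it onto the unit square. The rectangles $T^j([0,1]^2)$, $j\ge0$, exhaust the plane. They and their descendants are the *cells*. For each $k\in\mathbb Z$ the cells of width $r_k$, said to have *level* $k$, tile the plane in columns. A child has between $1/\Lambda$ and $3/5$ of its parent's height.

**Lemma 2.1.** *The heights of two intersecting cells of the same level have ratio at most $\Lambda^2$.*

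*Proof.* We induct on the number of generations to a common ancestor.

If the cells are in the same column, the ratio is at most $\Lambda$. This is clear for siblings. Otherwise the parents share a horizontal side. The pattern is symmetric under $y\mapsto1-y$, so the ratio equals that of the parents.

Suppose the cells are in adjacent columns. If their parents are in the same column, the ratio is at most $\Lambda\cdot\Lambda$. Otherwise both cells are thin, and the ratio equals that of the parents. ∎

Let $R=I\times J$ be a cell of height $H$. Let $\mathcal N(R)$ consist of the cells of the same level that meet $R$, or share a horizontal side with one that does. In each of three consecutive columns, these form a stack of at most $C$ cells. Their heights are comparable to $H$, and each stack covers the $cH$-neighbourhood of $J$.

### 2.2 The metric

Define
$$d(x,x')=\sup\{|f(x)-f(x')|:\ \operatorname{osc}_Rf\le\operatorname{width}(R)\text{ for every cell }R\}.$$
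Cells of level $k$ have diameter at most $r_k$, and the function $t$ is $1$-Lipschitz. Covering a horizontal segment by small cells gives $d((t,y),(t',y))=|t-t'|$. The next lemma shows that $d$ does not collapse vertically.

**Lemma 2.2.** *If $R,R'$ have level $k$ and $R'\notin\mathcal N(R)$, then $d(R,R')\ge cr_k$.*

*Proof.* Take nondecreasing $5$-Lipschitz surjections $g_1,g_2$ of $[0,1]$, with $g_1$ constant on $[0,\frac25]$ and on $[\frac35,1]$, and $g_2$ constant on $[\frac15,\frac45]$. Let $g(t,\cdot)$ be the identity for $t=0,1$, equal to $g_1$ for $t\in[\frac15,\frac25]$, and equal to $g_2$ for $t\in[\frac35,\frac45]$. Interpolate linearly in $t$. Then $g$ is $5$-Lipschitz in each variable, equals $y$ on the boundary of the square, and is independent of $y$ on each tall child.

Let $\kappa_j:\mathbb R^2\to\mathbb R^2$ act on each cell of level $j$ as the rescaled map $(t,y)\mapsto(t,g(t,y))$. Put $h_k=y$ and $h_{j+1}=h_j\circ\kappa_j$ for $j\ge k$.

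Fix a cell of level $k$ and height $H_0$, and a descendant $P$ of level $j$ and height $H_P$. The Lipschitz constants of $h_j|_P$ in the two variables satisfy
$$H_P\operatorname{LIP}_y(h_j|_P)\le\Big(\frac5\Lambda\Big)^{j-k}H_0,\qquad \operatorname{LIP}_t(h_j|_P)\le\sum_{i=k}^{j-1}\frac5{r_i}\Big(\frac5\Lambda\Big)^{i-k}H_0\le\frac{10H_0}{r_k}.$$
This follows by induction on $j$. On a tall child of $P$, the function $h_{j+1}$ does not depend on $y$. On a thin child, the vertical Lipschitz constant is multiplied by at most $5$ and the height is divided by $\Lambda$. On either kind, the horizontal constant increases by at most $5H_P\operatorname{LIP}_y(h_j|_P)/r_j$.

Hence $\operatorname{osc}_Ph_j\le11H_0r_j/r_k$. All $\kappa_i$ with $i\ge j$ map $P$ into itself. So $h_j$ converges to a function $h$ with
$$\operatorname{osc}_Ph\le11H_0r_j/r_k,\tag{2.1}$$
and $(t,y)\mapsto(t,h(t,y))$ maps each cell of level $k$ into itself.

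Write $R=I\times J$, with height $H$, and set
$$u(t,y)=\min\Big\{r_k,\ \operatorname{dist}(t,I)+\frac{r_k}{cH}\operatorname{dist}(h(t,y),J)\Big\}.$$
Then $u=0$ on $R$, and $u=r_k$ on every cell of level $k$ outside $\mathcal N(R)$. By (2.1), $u$ has oscillation at most $Cr_j$ on each cell of level $j\ge k$. This also holds for $j<k$, since $0\le u\le r_k$. So $u/C$ is admissible in the definition of $d$. ∎

### 2.3 The horizontal derivative controls oscillation

Let $f$ be $d$-Lipschitz. It is continuous, and Lipschitz on horizontal lines, with $|\partial_tf|\le\operatorname{Lip}(f,\cdot)$. Integrals and means in this section use Lebesgue measure.

**Lemma 2.3.** *If $M$ is large enough, then for every cell $R$ of level $k$,*
$$\int_R|f-f_R|\le Cr_k\int_R|\partial_tf|.\tag{2.2}$$
*If $R'$ has level $k$ and shares a horizontal side with $R$, then*
$$|f_R-f_{R'}|\le\frac{Cr_k}{|R|}\int_{R\cup R'}|\partial_tf|.\tag{2.3}$$

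*Proof.* Write $O(R)=\int_R|f-f_R|$. We claim that
$$O(R)\le C_0\Big(r_k\int_R|\partial_tf|+\sum_{P\text{ child of }R}O(P)\Big)\tag{2.4}$$
with an absolute constant $C_0$, independent of $M$.

Rescale $R$ to the unit square. Put $\bar f(y)=\int_0^1f(t,y)\,dt$ and $E=\int_R|\partial_tf|$. For each $t$ we have $\int_0^1|f(t,y)-\bar f(y)|\,dy\le E$. So for a tall child $P=I\times J$,
$$|I|\int_J|\bar f-\bar f_J|\le2|I|\int_J|\bar f-f_P|\le2O(P)+2|I|E.$$
The tall children with a given $J$ have total width $1/5$. Summing over them gives
$$\int_J|\bar f-\bar f_J|\le10\sum_PO(P)+2E.$$
The three intervals $J$ cover $[0,1]$, and consecutive ones overlap in length $1/5$. This proves (2.4).

Fix $M\ge2C_0$. Iterating (2.4) through $j$ generations gives
$$O(R)\le2C_0r_k\int_R|\partial_tf|+C_0^jr_{k+j}\operatorname{LIP}(f)|R|.$$
The last term tends to $0$, which proves (2.2).

For (2.3), suppose $R$ lies above $R'$. Put $E_0=R$. Let $E_{j+1}$ be the union of those tall children of the cells of $E_j$ that touch the bottom of $R$. Each cell of $E_j$ has the fraction $2/25$ of its area in $E_{j+1}$. By (2.2),
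$$|f_{E_{j+1}}-f_{E_j}|\le C\Big(\frac{25}2\Big)^j\frac{r_{k+j}}{|R|}\int_R|\partial_tf|.$$
This is summable, since $M\ge25$. Define $E_j'\subset R'$ in the same way, using the top side. The cells of $E_j$ are congruent, as are those of $E_j'$, and the two collections touch in pairs. Hence $|f_{E_j}-f_{E_j'}|\le2r_{k+j}\operatorname{LIP}(f)\to0$, and (2.3) follows. ∎

### 2.4 Proof of Theorem A

On $\mathbb R^m$, with coordinates $(t,y_1,\dots,y_{m-1})$, put
$$d(x,x')=\max_i d\big((t,y_i),(t',y_i')\big).$$
A cell of level $k$ is now a box $I\times J_1\times\dots\times J_{m-1}$ such that each $I\times J_i$ is a planar cell of level $k$. For each $x$ choose nested cells $R_k(x)\ni x$. Let $\mathrm{Box}_k(x,s)$ be the box centred at $x$ whose sides are $s$ times those of $R_k(x)$. Lemmas 2.1 and 2.2 give
$$\mathrm{Box}_k(x,c)\subset B(x,4r_k),\qquad B(x,cr_k)\subset\mathrm{Box}_k(x,C).\tag{2.5}$$
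They also show that at most $C$ cells of level $k$ meet $B(x,cr_k)$, all with sides comparable to those of $R_k(x)$. Passing to a parent multiplies each side by a factor in $[5/3,\Lambda]$. It follows that $d$ is proper, induces the usual topology, and makes $\mathcal L^m$ doubling.

*Poincaré inequality.* Fixing all coordinates except $(t,y_i)$ gives an isometric copy of our plane. On a cell $R$, let $A_i$ denote averaging over $(t,y_i)$. These operators are contractions of $L^1(R)$, and their product is the mean. Thus $\|f-f_R\|_1\le\sum_i\|f-A_if\|_1$, and (2.2) holds in $\mathbb R^m$.

Estimate (2.3) holds for two kinds of pairs of cells.

* If the cells differ only in that one $J_i$ is replaced by an adjacent interval, average the planar estimate over the other coordinates.
* If the cells are $I\times J$ and $I'\times J'$, with $I,I'$ adjacent and $|J\cap J'|\ge c|J|$, use (2.2) and integrate $\partial_tf$ over $(I\cup I')\times(J\cap J')$.

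By the description of $\mathcal N$, every cell of level $k$ meeting $B(x,cr_k)$ is reached from $R_k(x)$ by at most one step of the second kind and boundedly many of the first. Therefore
$$\int_{B(x,r)}|f-f_{B(x,r)}|\le Cr\int_{B(x,Cr)}|\partial_tf|\tag{2.6}$$
for all balls. In particular the space is $1$-PI.

*The chart.* We argue as in [KS]. Let $x$ be a Lebesgue point of $\partial_tf$ with respect to $d$-balls. By (2.6), the function $f-\partial_tf(x)\,t$ has mean oscillation $o(r)$ on $B(x,r)$. It is Lipschitz and the measure is doubling, so its oscillation there is also $o(r)$. Thus $f$ is differentiable at $x$ with respect to $t$. The derivative is unique because $\operatorname{Lip}(t,x)=1$.

*Weak tangents.* It suffices to consider base points $x_j$ and scale factors $1/r_{k_j}$. Let $T_j$ be the affine rescaling from the centred unit cube to $\mathrm{Box}_{k_j}(x_j,1)$, and let $d_j=d(T_j\cdot,T_j\cdot)/r_{k_j}$.

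By (2.5) at coarser levels, the Euclidean metric and the $d_j$ have the same bounded sets, uniformly in $j$. On a fixed bounded set, the pulled-back cells of level $k_j+i$ have sides between $c'\Lambda^{-i}$ and $C'(3/5)^i$, with $c',C'$ independent of $j$ and of $i\ge0$. By (2.5), the identity between $d_j$ and the Euclidean metric is then uniformly continuous there in both directions, uniformly in $j$. By Arzelà–Ascoli, a subsequence of $d_j$ converges locally uniformly to a proper metric on $\mathbb R^m$ inducing the usual topology. This limit is the weak tangent. ∎

## 3. Towers of covering graphs

The spaces in Theorem B are limits of coverings of finer and finer grids. This section gives a criterion for such a limit to be PI and one-dimensional. Unlike in the inverse limits of [CK], the maps between levels will not form an inverse system.

Fix integers $n,M\ge2$ and put $r_k=M^{-k}$. Let $\mathbb T=\mathbb R^n/4\mathbb Z^n$, with the $\ell^1$ metric. For $k\ge0$, let $G_k\subset\mathbb T$ be the axis-parallel grid graph with vertex set $r_k\mathbb Z^n/4\mathbb Z^n$.

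A *tower of exponent $Q$* consists of finite coverings $\varphi:\Gamma_k\to G_k$, with $\Gamma_0=G_0$, and continuous maps $q_k=q_k^m:\Gamma_m\to\Gamma_k$ for $k\le m$, with $q_m^m=\mathrm{id}$. Each $\Gamma_k$ has the path metric in which edges have length $r_k$. We require, for some $L\ge1$:

* **(T1)** $q_k^m$ multiplies lengths of paths by at most $L$.
* **(T2)** If $\varphi(x)$ lies in a vertex or closed edge of $G_k$, then $\varphi(q_kx)$ lies in the same vertex or edge.
* **(T3)** If $k<m$ and $\varphi(x)$ is a vertex of $G_k$, then $q_k^mx=q_k^{k+1}q_{k+1}^mx$.
* **(T4)** For each vertex $w$ of $\Gamma_k$, the set $\operatorname{ch}(w)=\{v\in\Gamma_{k+1}:\varphi(v)=\varphi(w),\ q_kv=w\}$ has diameter at most $Lr_k$.
* **(T5)** The degree $\deg_k$ of $\Gamma_k\to G_k$ satisfies $L^{-1}\le r_k^{Q-n}\deg_k\le L$.

**Proposition 3.1.** *In a tower, a subsequence of the $\Gamma_m$, with normalised length measure, converges to a compact, geodesic, Ahlfors $Q$-regular $1$-PI space $X$. It has $\dim_NX=1$, and its charts have dimension at least $n$. The maps converge to $\varphi:X\to\mathbb T$ and $q_k:X\to\Gamma_k$, and*
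$$d(x,y)-Cr_k\le d(q_kx,q_ky)\le L\,d(x,y).\tag{3.1}$$

*Proof.* Let $V_k$ be the vertex set of $\Gamma_k$. The free group on $a_1,\dots,a_n$ acts on $V_k$ by permutations, with $a_i$ moving a vertex one edge in direction $e_i$. Write $|g|$ for word length.

**Step 1: cores.** Fix a negative power $\delta$ of $M$ with $4(n+1)L\delta\le1$. Fix $m$. For $k\le m$ and $w\in V_k$, define $D_k=r_m\mathbb Z^n\cap[0,\delta r_k)^n$ and the *core*
$$Z(w)=\{x\in V_m:\ \varphi(x)\in\varphi(w)+D_k,\ d(q_kx,w)<r_k/2\}.$$
For $w\in V_m$ this is $\{w\}$. Let $z$ be a vertex of $G_k$. We prove three facts.

*(a) The cores $Z(w)$ with $\varphi(w)=z$ partition the vertices over $z+D_k$. Adjacent vertices over $z+D_k$ lie in the same core.*

A vertex $x$ over $z+D_k$ is within $n\delta r_k$ of a vertex over $z$. By (T1) and (T2), $q_kx$ is within $nL\delta r_k$ of a vertex $w$ over $z$. So $x$ lies in $Z(w)$ and in no other core of level $k$. If there are adjacent vertices over $z+D_k$, then $r_m<\delta r_k$, and (T1) gives the second claim.

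*(b) $a_i^{r_k/r_m}Z(w)=Z(a_iw)$.*

Let $\gamma$ be the path traced by this word from $x\in Z(w)$. Let $e$ be the edge of $G_k$ from $z=\varphi(w)$ in direction $e_i$. Either $\gamma$ lies over $e$, or $r_m<\delta r_k$. In both cases each point of $\gamma$ is within $(n+1)\delta r_k$ of a point over $e$.

By (T1) and (T2), $\varphi q_k\gamma$ stays in the $r_k/4$-neighbourhood of $e$ in $G_k$, which is a tree. So $q_k\gamma$ stays in the lift of that tree through $w$, whose other vertex is $a_iw$. Hence $\gamma$ ends in $Z(a_iw)$. Equality follows from (a), since all words act bijectively.

*(c) For $k<m$, the core $Z(w)$ is a disjoint union of sets $gZ(v)$ with $v\in\operatorname{ch}(w)$ and $|g|r_m\le nr_k$.*

A vertex over $z+D_{k+1}$ can be joined to a vertex over $z$ through vertices over $z+D_{k+1}$. By (T3), and (a) at both levels, the part of $Z(w)$ over $z+D_{k+1}$ is therefore $\bigsqcup_{v\in\operatorname{ch}(w)}Z(v)$. Translates of $D_{k+1}$ tile $D_k$. By (a), the corresponding words $a_1^{j_1}\cdots a_n^{j_n}$ carry this part onto the other parts.

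**Step 2: distances.** Taking $m=k+1$ in (b) gives $a_i^M\operatorname{ch}(w)=\operatorname{ch}(a_iw)$. Every vertex of $\Gamma_{k+1}$ is within $nr_k$ of some set $\operatorname{ch}(w)$. With (T4), induction shows that every $\Gamma_k$ is connected. By (b), all cores of level $k$ then have the same cardinality,
$$|Z(w)|=|D_k|\deg_m/\deg_k\asymp(r_k/r_m)^Q.\tag{3.2}$$

Given $x\in V_m$, put $w_m=x$. Successively choose $w_k=w_k(x)\in V_k$ with $d(w_{k+1},\operatorname{ch}(w_k))\le nr_k$. By (T4), (b) and (c),
$$Z(w_k)\text{ is a disjoint union of sets }gZ(w_{k+1})\text{ with }|g|r_m\le Cr_k.\tag{3.3}$$
Summing over scales gives $Z(w_k)\subset B(x,Cr_k)$, and hence $d(q_kx,w_k)\le Cr_k$. By (b), $d(Z(w),Z(w'))\le d(w,w')$ for $w,w'\in V_k$. This proves (3.1) on $\Gamma_m$. Taking $k=0$ bounds the diameters uniformly.

**Step 3: volume.** By (3.2), the ball $B(x,Cr_k)$ contains at least $c(r_k/r_m)^Q$ vertices.

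Conversely, each vertex of $B(x,r_k)$ is moved to a point over a vertex of $G_k$ by one of $(r_k/r_m)^n$ fixed words of length at most $nr_k/r_m$. By (T1), the $q_k$-image of that point is one of boundedly many vertices $w$. Each such $w$ accounts for $\deg_m/\deg_k$ points. So $B(x,r_k)$ has at most $C(r_k/r_m)^Q$ vertices.

Thus normalised length measure is uniformly $Q$-regular at scales above $r_m$. Since vertices have degree $2n$, it is uniformly doubling at all scales.

**Step 4: the Poincaré inequality.** Let $u$ be Lipschitz on $\Gamma_m$. For $y\in V_m$, let $|\nabla u|(y)$ be $r_m^{-1}$ times the integral of $|u'|$ over the edges at $y$. Words act by permutations, so for $E\subset V_m$,
$$|u_E-u_{gE}|\le\frac{|g|r_m}{|E|}\sum_{d(y,E)\le|g|r_m}|\nabla u|(y).\tag{3.4}$$
Put $A_j(x)=(r_m/r_j)^Q\sum_{y\in B(x,Cr_j)}|\nabla u|(y)$. By (3.2)–(3.4),
$$|u_{Z(w_{j+1}(x))}-u_{Z(w_j(x))}|\le Cr_jA_j(x).$$

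Let $B$ be a ball in $V_m$ with centre $x_0$ and radius comparable to $r_k$. Put $\bar u=u_{Z(w_k(x_0))}$. For $x\in B$ we have $d(w_k(x),w_k(x_0))\le Cr_k$, so (b) and (3.4) give $|u_{Z(w_k(x))}-\bar u|\le Cr_kA_k(x)$. Telescoping, and using Step 3 when exchanging sums, we get
$$\sum_{x\in B}|u(x)-\bar u|\le C\sum_{j=k}^mr_j\sum_{x\in B}A_j(x)\le Cr_k\sum_{y\in CB}|\nabla u|(y).$$

On an edge $e$ at $x$ we have $\int_e|u-u(x)|\le r_m\int_e|u'|$. This gives the $1$-Poincaré inequality on $\Gamma_m$ for radii at least $r_m$. Smaller balls are connected and have length comparable to their radius, so for them it is immediate.

**Step 5: the limit.** Gromov compactness, Arzelà–Ascoli and (F2) give $X$, the limit maps and (3.1).

Cover $\Gamma_k$ by two families: the $r_k/3$-balls about vertices, and the closed middle thirds of edges. Each family is $r_k/3$-separated. By (3.1), their preimages under $q_k$ are $r_k/(3L)$-separated families of sets of diameter at most $Cr_k$. So $\dim_NX\le1$. Equality holds because $X$ is a nontrivial continuum.

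Through each point of $X$, and for each $i$, there is a $1$-Lipschitz curve whose $\varphi$-image has velocity $e_i$. It is a limit of such curves in $\Gamma_m$. Now apply (F5) in local coordinates on $\mathbb T$. ∎

## 4. A tower with $n=2$ and $Q=3$

The idea is to replace the monodromy around each square by $M$ copies of an $M$-th root of it, placed around $M$ small squares.

Take $M=20$. In $S=[0,1]^2$, *mark* $M$ pairwise disjoint closed squares $S_1,\dots,S_M\subset[\frac15,\frac45]^2$ of the $1/M$-grid. Let $P$ be $S$ minus their interiors. Let $\theta:\partial S\to\mathbb R/\mathbb Z$ and $\theta_j:\partial S_j\to\mathbb R/\mathbb Z$ be normalised anticlockwise arclength. Extend $\theta$ radially to the collar $S\setminus(0.1,0.9)^2$.

There is a Lipschitz map $\beta:P\to\mathbb R/\mathbb Z$ equal to $M\theta$ on the collar and to $\theta_j$ on $\partial S_j$. Indeed, the sum of the normalised angle functions about the centres of the $S_j$ has the same winding numbers as these data. It therefore differs from them by a real Lipschitz function, which extends to $P$. Fix also a Lipschitz function $\zeta$ equal to $1$ on $\partial S$ and to $0$ off the collar. Transfer these objects by similarity to every square $S$ of every $G_k$.

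**The next graph.** Suppose $\Gamma_k$ is given. For a square $S$ of $G_k$, the set $C_S=\varphi^{-1}(\partial S)\subset\Gamma_k$ is a union of circles. Write $x\cdot s$ for the point reached from $x\in C_S$ by $s\in\mathbb R$ anticlockwise turns over $\partial S$. Put
$$\tilde P_S=\{(p,x)\in P\times C_S:\ \beta(p)=M\theta(\varphi x)\}.$$
This covers $P$ with degree $M\deg_k$. Its part over $\partial S$ is identified with $C_S\times\{0,\dots,M-1\}$ by
$$(x,j)\mapsto(\varphi x,\ x\cdot(j/M)).$$
Using this identification, glue all the $\tilde P_S$ to $\Gamma_k\times\{0,\dots,M-1\}$. The result $\Sigma$ covers $\mathbb T$ minus the interiors of the marked squares. Let $\Gamma_{k+1}\subset\Sigma$ be the part over $G_{k+1}$. Then (T5) holds with $Q=3$.

**A map $\Pi:\Sigma\to\Gamma_k$.** Over the collar, $\theta(\varphi x)-\theta(p)$ has a locally constant representative $o(p,x)\in\{0,\frac1M,\dots,\frac{M-1}M\}$. Put $\Pi(p,x)=x\cdot(-\zeta(p)o(p,x))$ there, and $\Pi(p,x)=x$ elsewhere.

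Over $G_k$ this is the projection $(x,j)\mapsto x$, so $\Pi$ is well defined. It multiplies lengths by at most a constant $L\ge1$ independent of $k$. Over the boundary of a marked square it *preserves* lengths: one turn about $S_j$ has length $4r_k/M$, and it moves $x$ by $1/M$ of a turn about $S$.

**The maps $q_k^m$.** We construct these by descending induction on $k$, starting from the identity. They will satisfy (T1), map the part over each square $S$ of $G_k$ into $C_S$, and satisfy $\varphi q_k=\varphi$ over $G_k$.

Suppose $q_{k+1}$ is given. Define $J:\Gamma_m\to\Sigma$ on the part over a closed square $S'$ of $G_{k+1}$ as follows.

* If $S'$ is marked, put $J(x)=q_{k+1}x$.
* If $S'$ is unmarked, $\Sigma$ is a trivial covering over $S'$. Let $J(x)$ be the point over $\varphi(x)$ in the sheet containing $q_{k+1}x$.

Both rules give $q_{k+1}$ over $G_{k+1}$, so $J$ is continuous. Put $q_k=\Pi\circ J$.

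Over an unmarked square, $J$ preserves lengths and $\Pi$ multiplies them by at most $L$. Over a marked square, $J$ multiplies them by at most $L$ and $\Pi$ preserves them. So (T1) holds with the same $L$. The other two inductive properties are immediate, as are (T2) and (T3).

Finally, $\operatorname{ch}(w)=\{w\}\times\{0,\dots,M-1\}$. Let $S$ have $\varphi(w)$ as a corner. Take a loop in $G_{k+1}\cap S$, based at that corner and of length at most $Cr_k$, that encircles exactly one marked square once, anticlockwise. Its lift joins $(w,j)$ to $(w,j+1)$ for $j<M-1$. This gives (T4), after enlarging $L$.

Proposition 3.1 now gives a $3$-regular space with $\dim_N=1$ whose charts have dimension at least $2$. A chart of dimension at least $3$ would contradict Theorem C, which is proved independently in Section 6. This proves Theorem B for $(n,Q)=(2,3)$.

## 5. Towers for all $n\ge2$ and $Q>n+1$

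Let $G\subset\mathbb R^n$ be the unit grid graph. For $p\in\mathbb R^n$, let $F(p)$ be the convex hull of $\mathbb Z^n\cap(p+[-0.9,0.9]^n)$. It is a face of the unit cube tiling. If $p$ lies in a vertex or closed edge of $G$, then $F(p)$ is contained in that vertex or edge.

### 5.1 The building block

**Lemma 5.1.** *There is $A=A(n)\ge100$ such that the following holds for all integers $M\ge A$ and $N\ge AM$. There is an $N$-sheeted covering graph $G'\to M^{-1}G$, written $y\mapsto\bar y$, to which the translations by $\mathbb Z^n$ lift as an action. There is also a continuous equivariant map*
$$h:\{(p,y)\in\mathbb R^n\times G':|p-\bar y|_\infty\le1/M\}\to G$$
*such that:*

* **(H1)** $h(p,y)\in F(p)$.
* **(H2)** $d(h(p,y),h(p',y'))\le A|p-p'|+\frac12d(y,y')$ *whenever* $|p-p'|+d(y,y')$ *is below a fixed positive threshold.*
* **(H3)** *The part of $G'$ over the boundary of the square $[0,1/M]^2\times\{0\}$ is connected.*

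The factor $\frac12$ in (H2) is what keeps Lipschitz constants bounded under iteration.

*Proof.* Call the points $b\in M^{-1}\mathbb Z^n$ *sites*. Over each site we place $N$ *tokens*, which will be the vertices of $G'$. To each token $v$ over $b$ we attach a map
$$\sigma_v:U_b=b+[-3/M,3/M]^n\to G.$$
We then match the tokens over adjacent sites $b,b'$ so that matched tokens satisfy
$$d(\sigma_v(p),\sigma_{v'}(p))\le\frac1{2M}\qquad(p\in U_b\cap U_{b'}).\tag{5.1}$$
Informally, tokens wait at lattice points and travel between them on conveyor belts. All choices are made $\mathbb Z^n$-equivariantly. Implied constants depend only on $n$, and $A$ is taken large compared with them.

**Data.** Write $[a]=[-a,a]^n$. Fix smooth functions $\eta,\psi,\lambda',\lambda'':\mathbb R^n\to[0,1]$ as follows.

* The integer translates $\eta_z=\eta(\cdot-z)$ form a partition of unity, and $\operatorname{supp}\eta\subset[0.55]$.
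* The translates $\psi_z$ form a partition of unity, $\operatorname{supp}\psi\subset[0.8]$, and $\psi\ge c_0>0$ on $[0.7]$.
* $\lambda'=1$ on $[0.6]$, with support in $[0.65]$.
* $\lambda''=1$ on $[0.85]$, with support in $[0.9]$.

Put $\lambda_{zw}(p)=\lambda'(p-z)\lambda''(p-w)$, and define the Whitney-type $1$-forms $\alpha_{zw}=\eta_z\,d\psi_w$. For $|z-w|_\infty\le1$, choose a constant-speed shortest path $\gamma_{zw}:[0,1]\to G$ from $z$ to $w$. Let $\chi$ equal $0$ on $(-\infty,\frac13]$ and $1$ on $[\frac23,\infty)$, and be linear in between. Put $H=\lfloor c_0N/(2\cdot3^n)\rfloor\asymp N$.

**Tokens.** Round each $N\psi_z(b)$ up or down to an integer $N_z(b)$, keeping the sum equal to $N$. Let $z$ *own* $N_z(b)$ of the tokens over $b$.

If $|b-z|_\infty\le0.7$, then for each of the $3^n$ points $w$ with $|z-w|_\infty\le1$, place $H$ of the tokens owned by $z$ in slots $1,\dots,H$ of a *belt* $(z,w)$. There are enough tokens, by the choice of $H$. For the token $v$ in slot $s$, put
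$$\sigma_v(p)=\gamma_{zw}\Big(\lambda_{zw}(p)\,\chi\Big(\frac{s+N\alpha_{zw}(b)(p-b)}H\Big)\Big).$$
For every other token owned by $z$, put $\sigma_v\equiv z$.

All $\sigma_v$ are $O(1)$-Lipschitz. Also $\sigma_v(p)\in F(p)$: the owner $z$ lies in $F(p)$, and if $\lambda_{zw}(p)\ne0$, then so do $w$ and the path $\gamma_{zw}$.

**Moving the belts.** Let $b'=b+e_i/M$ and $\Delta_w=N_w(b')-N_w(b)$. Consider the matrix $\eta_z(b)\Delta_w$, indexed by the boundedly many $z$ with $\eta_z(b)\ne0$ and $w$ with $\Delta_w\ne0$. Its row sums are $0$ and its column sums are $\Delta_w$.

Round the entries outside one row and one column, and solve for the remaining entries so as to keep these sums. Extend by zero. This gives integers $j_{zw}$ with
$$\sum_wj_{zw}=0,\qquad\sum_zj_{zw}=\Delta_w,\qquad j_{zw}=N\alpha_{zw}(b)(b'-b)+O(N/M^2+1).\tag{5.2}$$
In particular $|j_{zw}|\le H/10$. If $j_{zw}\ne0$, then $|b-z|_\infty\le0.55$ and $|b-w|_\infty\le0.8+1/M$. In that case the belt $(z,w)$ exists at both sites, and $\lambda_{zw}=1$ on $U_b\cup U_{b'}$.

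Match slot $s$ of the belt $(z,w)$ at $b$ with slot $s+j_{zw}$ of the same belt at $b'$, whenever both exist. By (5.2), the two arguments of $\chi$ differ by
$$\frac{j_{zw}+N\alpha_{zw}(b')(p-b')-N\alpha_{zw}(b)(p-b)}H=O\Big(\frac1{M^2}+\frac1N\Big)=O\Big(\frac1{AM}\Big).$$
So these pairs satisfy (5.1).

**The remaining tokens.** Each unmatched token has a constant map $\sigma_v$, whose value is a lattice point.

* A token owned by $z$ and in no belt has value $z$.
* If a belt $(z,w)$ exists at only one of the two sites, then $\lambda_{zw}=0$ on the relevant domain, and its tokens have value $z$.
* If $j_{zw}>0$, the last $j_{zw}$ slots at $b$ are unmatched and have value $w$. The first $j_{zw}$ slots at $b'$ are unmatched and have value $z$. Here we use $N\alpha_{zw}(b)(p-b)/H=O(1/M)$, and likewise at $b'$.
* If $j_{zw}<0$, the same holds with $|j_{zw}|$ slots and the two sites exchanged.

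For a lattice point $u$, let $\ell_u$ be the number of belts $(u,\cdot)$ present at both sites. The numbers of unmatched tokens of value $u$ at $b$ and at $b'$ are
$$N_u(b)-\ell_uH+\sum_zj_{zu}^++\sum_wj_{uw}^-\qquad\text{and}\qquad N_u(b')-\ell_uH+\sum_zj_{zu}^-+\sum_wj_{uw}^+.$$
These are equal by (5.2). Complete the matching by pairing tokens of equal value. The matchings are the edges of the covering $G'$.

At the four sites of the square in (H3), all $\sigma_v$ are identically $0$, because $F(p)=\{0\}$ on their domains. So any matching along these four edges satisfies (5.1). Change the matching on one of them, and on its translates, so that the monodromy around the square is an $N$-cycle. This gives (H3).

**The map $h$.** Let $y$ be at fraction $s$ along the edge from $v$ to $v'$, and let $|p-\bar y|_\infty\le2/M$. Define $h(p,y)$ as the point at fraction $s$ along the geodesic from $\sigma_v(p)$ to $\sigma_{v'}(p)$.

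This geodesic has length less than $1$, so it stays in the subgraph $G\cap F(p)$. This gives (H1). By (5.1), $h$ is locally $\frac12$-Lipschitz in $y$. Unit balls in $G$ are trees, and the distance between two geodesics in a tree is convex. So $h$ is locally $O(1)$-Lipschitz in $p$. Changing one variable at a time within this larger domain gives (H2). ∎

### 5.2 Iteration

We iterate a pair consisting of a covering and a contraction, following the formalism of [N].

Given $Q>n+1$, choose $M\ge A$ with $M^{Q-n-1}\ge2A$. Choose each $N_k$ to be the floor or the ceiling of $M^{Q-n}$, so that $N_1\cdots N_k\,r_k^{Q-n}\in[\frac12,2]$ for all $k$. Fix a block from Lemma 5.1 for each of these at most two values. Put
$$K=\{(p,q)\in\mathbb R^n\times G:|p-q|_\infty\le1\}/\mathbb Z^n.$$
Let $K_k'$ be the domain of $h$ modulo $\mathbb Z^n$, for the block with $N=N_k$. There are two maps $K_k'\to K$:
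$$f(p,y)=(Mp,M\bar y),\qquad\iota(p,y)=(p,h(p,y)).$$
The first is a covering of degree $M^nN_k$. The second is well defined by (H1).

Define $K_0$ like $K$, but modulo $4\mathbb Z^n$, and let $f_0:K_0\to K$ be the natural covering. Inductively put
$$K_{k+1}=\{(x,x')\in K_k\times K'_{k+1}:f_k(x)=\iota(x')\},\qquad f_{k+1}(x,x')=f(x').$$
The projection $K_{k+1}\to K'_{k+1}$ is a pulled-back covering, so $f_{k+1}$ is a covering. The other projections give maps $K_m\to K_k$ for $k\le m$. Let $\varphi:K_m\to\mathbb T$ be the $p$-coordinate of the image in $K_0$. By induction, the $p$-coordinate of $f_k$ is $M^k\varphi$ modulo $\mathbb Z^n$.

Let $\Gamma_k=f_k^{-1}\{p=q\}$. The covering $f_k:\Gamma_k\to G/\mathbb Z^n$ factors as $\varphi$ followed by the covering $M^k:G_k\to G/\mathbb Z^n$. So $\varphi:\Gamma_k\to G_k$ is a covering, of degree $N_1\cdots N_k$. This is (T5).

The coordinates $(q,p-q)$ identify $K$ with $(G/\mathbb Z^n)\times[-1,1]^n$. Accordingly $K_k\cong\Gamma_k\times[-1,1]^n$. Let $q_k:K_m\to K_k\to\Gamma_k$ be the resulting projection, and let $q_k^m$ be its restriction to $\Gamma_m$.

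In the local coordinates given by the coverings, rescaled by $r_k$, the maps $\varphi,q_{k+1},q_k$ on $K_{k+1}$ become $p$, $y$ and $h(p,y)$. So (H2) gives $\varepsilon>0$, independent of $k<m$, such that
$$d(q_kx,q_kx')\le A|\varphi x-\varphi x'|+\tfrac12d(q_{k+1}x,q_{k+1}x')\tag{5.3}$$
whenever $|\varphi x-\varphi x'|+d(q_{k+1}x,q_{k+1}x')<\varepsilon r_k$. We now check the remaining axioms.

*(T1).* For a path $\gamma$ in $\Gamma_m$, (5.3) gives
$$\operatorname{length}(q_k\gamma)\le A\operatorname{length}(\gamma)+\tfrac12\operatorname{length}(q_{k+1}\gamma).$$
Since $q_m\gamma=\gamma$, it follows that $\operatorname{length}(q_k\gamma)\le2A\operatorname{length}(\gamma)$.

*(T2).* For $k<m$, suitable lifts of $\varphi(x)$ and $\varphi(q_kx)$ are $r_kp$ and $r_kh(p,y)$. Apply (H1).

*(T3).* Suppose $\varphi(x)$ is a vertex of $G_k$. By (T2), $\varphi(q_{k+1}x)=\varphi(x)$. So the image of $x$ in $K_{k+1}$ already lies in $\Gamma_{k+1}$, and equals $q_{k+1}x$. This gives (T3).

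*(T4).* The set $\operatorname{ch}(w)$ consists of the points $(w,(0,y))$ with $\bar y=0$. By (H3), any two such $y$ are joined by a path of at most $4N_{k+1}$ edges over the small square. Along this path $h(\bar y,y)=0$, so $q_k$ is constantly $w$ along its lift to $\Gamma_{k+1}$. The lift therefore joins the two corresponding points of $\operatorname{ch}(w)$. Its length is at most $Cr_k$.

Proposition 3.1 now gives a space $X$ with every property in Theorem B, except possibly the upper bound on analytic dimension.

### 5.3 The analytic dimension is exactly $n$

Inequality (5.3) passes to $X$. Let $\gamma:D\to X$ be a fragment, and let $t$ be a point at which $(\varphi\gamma)'$ exists. The numbers $s_k=\operatorname{Lip}(q_k\gamma,t)$ are bounded and satisfy $s_k\le A|(\varphi\gamma)'(t)|+\frac12s_{k+1}$. Hence $s_k\le2A|(\varphi\gamma)'(t)|$.

For $t<t'$ in $D$, it follows that
$$d(q_k\gamma(t),q_k\gamma(t'))\le2A\int_{[t,t']\cap D}|(\varphi\gamma)'|+L\operatorname{LIP}(\gamma)\,\big|[t,t']\setminus D\big|.$$
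Let $k\to\infty$, using (3.1), and apply Lebesgue differentiation. This gives
$$\operatorname{Lip}(\gamma,t)\le2A|(\varphi\gamma)'(t)|\quad\text{for almost every }t\in D.\tag{5.4}$$

Suppose that $(U,\psi)$ is a chart of positive measure and dimension $n'>n$. The differential $D\varphi(x):\mathbb R^{n'}\to\mathbb R^n$ has a nontrivial kernel at almost every $x\in U$. So for each $\epsilon>0$ there are a set $U'\subset U$ of positive measure and a cone $\mathcal C$ with $|D\varphi(x)v|\le\epsilon|v|$ for all $x\in U'$ and $v\in\mathcal C$.

By (F1), some fragment satisfies $\gamma(t)\in U'$ and $0\ne(\psi\gamma)'(t)\in\mathcal C$ on a set of positive measure. At almost every such $t$, (5.4) gives
$$0<|(\psi\gamma)'(t)|\le\operatorname{LIP}(\psi)\operatorname{Lip}(\gamma,t)\le2A\epsilon\operatorname{LIP}(\psi)\,|(\psi\gamma)'(t)|.$$
This is impossible for small $\epsilon$. Theorem B follows. ∎

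## 6. Rigidity below dimension $n+1$

*Proof of Theorem C.* By (1.1), $X$ is doubling. Let $(Y,\nu,\varphi)$ be a tangent as in (F3). It is proper, and $\nu$ satisfies (1.1), possibly with another constant. Choose coordinates on $\mathbb R^n$ in which $e_1,\dots,e_n$ are unit vectors. Call the geodesics given by (F3) for $v=e_i$ the *$i$-lines*.

**Step 1: the fibres of $\varphi$ are totally disconnected.** Let $r\le1$, $p\in\mathbb R^n$, and let $S\subset\mathbb R^{n-1}$ be a box. Put
$$E=B(y,\rho)\cap\varphi^{-1}(p+[0,r]\times S),\qquad E'=B(y,\rho+1)\cap\varphi^{-1}(p+[0,1]\times S).$$
A $1$-line meeting $E$ spends time at most $r$ in $E$, and time $1$ in $E'$. So $\nu(E)\le r\nu(E')$. Repeating this in each direction gives
$$\nu\big(B(y,\rho)\cap\varphi^{-1}(p+[0,r]^n)\big)\le r^n\nu(B(y,\rho+n)).\tag{6.1}$$

Suppose a fibre contains a nontrivial connected set. For small $r$, a fixed ball then contains at least $c/r$ disjoint $r$-balls centred on that fibre. Each has measure at least $cr^s$, and all of them project into one cube of side $Cr$. By (6.1), $r^{s-1}\le Cr^n$. This fails as $r\to0$, because $s<n+1$.

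**Step 2: a differential calculus on $Y$.** Let $\mathcal A$ be the algebra of functions on $Y$ that agree near each point with $\zeta\circ\varphi$, for some smooth $\zeta$ depending on the point. Since $\varphi$ is open, the local formula $\partial_i(\zeta\circ\varphi)=(\partial_i\zeta)\circ\varphi$ defines operators on $\mathcal A$. Along an $i$-line, $(g\circ\gamma)'=(\partial_ig)\circ\gamma$. Hence
$$\int_Y\partial_ig\,d\nu=0\qquad\text{for all compactly supported }g\in\mathcal A.\tag{6.2}$$

By Step 1, each $y\in Y$ has arbitrarily small compact, relatively open neighbourhoods in its fibre. Thickening one slightly gives an arbitrarily small bounded open set $W\ni y$ with $\varphi(y)\notin\varphi(\partial W)$. If $\zeta$ vanishes near $\varphi(\partial W)$, then $\mathbf 1_W\,\zeta\circ\varphi\in\mathcal A$. So $\mathcal A$ separates points. By Stone–Weierstrass, it is uniformly dense in the continuous functions on each compact set.

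**Step 3: degree.** Fix such $y$ and $W$, and translate so that $\varphi(y)=0$. Choose $\epsilon>0$ with $|\varphi|\ge3\epsilon$ on $\partial W$.

Suppose $Y$ has topological dimension less than $n$. A continuous map from a compact metric space of dimension less than $n$ into $\mathbb R^n$ can be uniformly approximated by maps omitting any given value [HW, Theorem VI.1]. With Step 2, this gives $\Phi\in\mathcal A^n$ with $|\Phi-\varphi|<\epsilon$ and $\Phi\ne0$ on $\overline W$.

Choose a smooth $\omega\ge0$ with $\omega(0)>0$, supported in $B(0,\epsilon)\setminus\Phi(\overline W)$. Put $\Phi_\tau=(1-\tau)\varphi+\tau\Phi$ and $D\Phi_\tau=(\partial_i\Phi_\tau^j)_{j,i}$. Consider the usual integral formula for the degree,
$$I(\tau)=\int_W\omega(\Phi_\tau)\det D\Phi_\tau\,d\nu.$$
The classical identity
$$\partial_\tau\big[\omega(\Phi_\tau)\det D\Phi_\tau\big]=\sum_i\partial_i\Big[\omega(\Phi_\tau)\sum_j(\operatorname{cof}D\Phi_\tau)_{ji}\,\partial_\tau\Phi_\tau^j\Big]$$
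holds on $Y$, because locally it is an identity for smooth maps of $\mathbb R^n$. The bracketed functions vanish near $\partial W$, so (6.2) shows that $I$ is constant. But $I(0)=\int_W\omega(\varphi)\,d\nu>0$, while $I(1)=0$.

Thus $Y$ has topological dimension at least $n$, and (F4) gives $\dim_NX\ge n$. ∎

*Proof of Corollary D.* Theorem C excludes $Q<n+1$, and Theorem B covers $Q>n+1$.

For $Q=n+1$, take the product of the space from Section 4 with a flat $(n-2)$-torus. It is $(n+1)$-regular, and it is $1$-PI by Fubini's theorem. By (F4) it has $\dim_N\le n-1$. Its charts have dimension at least $n$ by (F5), and a chart of larger dimension would contradict Theorem C. ∎
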